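\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\nablah}{\nabla_{\!H}}
\newcommand{\Deltah}{\Delta_{H}}
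\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fl}{Fl}
\newcommand{\divh}{\dv_{H}}

\title[Stochastic Navier--Stokes Equations with Horizontal Viscosity]{Global Leray--Hopf Solutions of the Stochastic Navier--Stokes Equations with Horizontal Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q30; Secondary: 35D30, 35K65, 35R60, 60H15, 76D03.}
\keywords{Navier--Stokes equations, horizontal viscosity, Leray--Hopf solutions, compensated compactness, regularization by noise}

\begin{document}

\begin{abstract}
We prove that the 3D Navier--Stokes equations with only horizontal viscosity, driven by a non-degenerate additive noise, have global Leray--Hopf martingale solutions on $\R^3$ and $\T^3$ for all initial data in $L^2$. The noise may be smooth, one-dimensional and arbitrarily weak. Without noise, we obtain global Leray--Hopf solutions for all initial data in $L^2$ and a residual set of forces in the dual of the energy space. The main step is a compactness theorem which needs no vertical regularity: concentrations do not affect the limit equation, and oscillations survive only where the vertical velocity is horizontally constant. The noise makes this set negligible. The problem with neither noise nor force remains open.
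\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

In the ocean and the atmosphere, turbulent mixing is far more efficient along horizontal planes than across them \cite{Ped}. This leads to the 3D Navier--Stokes equations with only horizontal viscosity. For full viscosity, the theorem of Leray \cite{Leray} and Hopf \cite{Hopf} gives a global weak solution for every initial velocity of finite energy. Whether this remains true without vertical viscosity has stayed open, for deterministic and for random forces, and even for smooth initial data. The energy controls no vertical derivative of the horizontal velocity, so approximate solutions may oscillate or concentrate in the vertical direction. We answer the question affirmatively in the presence of an arbitrarily weak additive noise, and also for generic deterministic forces.

A similar lack of compactness is pointed out by Saal and Slav\'ik \cite{SS} in their work on the stochastic primitive equations with horizontal viscosity. There, the horizontal velocity is viewed as a quantity which diffuses within horizontal planes and is merely transported across them, and this structure is used to propagate vertical regularity of the data. We use it to create compactness when there is no regularity to propagate. Vertical transport with a horizontally varying speed tilts thin layers, and tilted layers are destroyed by the horizontal viscosity. The role of the noise is to guarantee that the speed does vary.

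\subsection{Navier--Stokes equations with horizontal viscosity}
Let $D=\R^3$ or $D=\T^3=(\R/2\pi\mathbb Z)^3$. We write $x=(x_H,z)$ with $x_H=(x_1,x_2)$, and we denote the horizontal gradient, divergence and Laplacian by $\nablah$, $\divh$ and $\Deltah$. The velocity $u=(v,w)$ has a horizontal part $v$ and a vertical part $w$. We consider
\begin{equation}\label{eq:NS}
\begin{gathered}
\mathrm{d}u+\big[\dv(u\otimes u)-\Deltah u-\varepsilon\partial_z^2u+\nabla p\big]\dd t=f\dd t+\mathrm{d}Z,\\
\dv u=0,\qquad u(0)=u_0,
\end{gathered}
\end{equation}
in $(0,\infty)\times D$. Here $f$ is a deterministic force and $Z=\sum_k\sigma_kW_k$, where $\sigma_k$ are divergence-free vector fields and $W_k$ are independent Brownian motions. We are interested in the case $\varepsilon=0$. The equations with $0<\varepsilon\le1$ serve as approximations. The following example shows the difficulty.

\begin{example}\label{ex:layers}
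Let $\alpha$ be smooth and $2\pi$-periodic, with mean value one and $\alpha=0$ on $[\pi,2\pi]$. The fields
\[
u_n=\big(\alpha(nz)e^{-t}\sin x_2,\ \alpha(nz+\pi)e^{-4t}\sin 2x_1,\ 0\big)
\]
satisfy $u_n\cdot\nabla u_n=0$ and solve \eqref{eq:NS} on $\T^3$ with $\varepsilon=0$ and $f=Z=0$. They are bounded in the energy space and converge weakly to $u=(e^{-t}\sin x_2,e^{-4t}\sin2x_1,0)$. This limit is not a solution, because $\partial_tu=\Deltah u$ while the third component of $\operatorname{curl}(u\cdot\nabla u)$ equals $-3e^{-5t}\sin 2x_1\sin x_2$.
\end{example}

\subsection{Previous results - deterministic}
The analysis of \eqref{eq:NS} with $\varepsilon=0$ and $Z=0$ goes back to Chemin, Desjardins, Gallagher and Grenier \cite{CDGG}. They proved local existence for data with more than half a vertical derivative in $L^2$, and global existence if such data are small. Uniqueness in this class is due to Iftimie \cite{Ift}. The theory was extended to critical spaces by Paicu \cite{Pai} and by Chemin and Zhang \cite{CZ}, and to data with a small vertical derivative by Liu, Paicu and Zhang \cite{LPZ}. An exposition is given in \cite[Chapter 6]{BCD}. In all these works, compactness comes from a vertical regularity estimate, which closes only for short times or under a smallness condition.

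The hydrostatic counterpart of \eqref{eq:NS} is better understood. The primitive equations with horizontal viscosity have global strong solutions for large data by the work of Cao, Li and Titi \cite{CLT}. Hussein, Saal and Wrona \cite{HSW} constructed weak solutions of that system for data with one vertical derivative in $L^2$.

\subsection{Previous results - stochastic}
For full viscosity, the Leray--Hopf theory was carried over to random forces by Bensoussan and Temam \cite{BT}. Martingale solutions were constructed by Flandoli and Gatarek \cite{FG} in bounded domains and by Brze\'zniak and Motyl \cite{BrM} in unbounded ones.

For horizontal viscosity, Liang, Zhang and Zhu \cite{LZZ} proved global well-posedness in two dimensions for data with one vertical derivative. A two-dimensional anisotropic magnetohydrodynamic system is studied in \cite{Rah}. In three dimensions, Bessaih and Millet \cite{BM} obtained global solutions after adding a nonlinear damping term, which makes a vertical regularity estimate possible. The paper \cite{SS} also works with vertically regular data. We are not aware of any global existence result in the energy class for \eqref{eq:NS} with $\varepsilon=0$ and arbitrary large data.

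That noise can improve the solvability of a partial differential equation is known, for instance, from the work of Flandoli, Gubinelli and Priola \cite{FGP}. The idea of replacing the noise by a generic rough perturbation appears in Galeati and Gubinelli \cite{GG}.

\subsection{Main results}
Precise definitions are given in Section \ref{sec:pre}. The space of divergence-free $L^2$ fields is denoted by $H$, and $V'$ is the dual of $V=\{u\in H\mid\nablah u\in L^2\}$. An \emph{approximating sequence} is a weakly convergent sequence of weak solutions with bounded energies and vertical viscosities $0\le\varepsilon_n\to0$, see Definition \ref{def:approx}. Its initial data need only converge weakly. For a measurable function $w$ on $(0,\infty)\times D$, we define the \emph{flat set}
\[
\Fl(w)=\big\{(t,x)\mid w(t,x+2^{-j}e_a)=w(t,x)\text{ for }a=1,2\text{ and all large }j\in\N\big\}.
\]
It is determined up to a null set. If $\nablah w\in L^2_\loc$, then $\nablah w=0$ a.e.\ on $\Fl(w)$.

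\begin{theorem}[Compactness]\label{thm:compact}
Let $f\in L^2_\loc([0,\infty);V')$, let $Z\in\cZ$ be a fixed path, and let $(u_n)$ be an approximating sequence for $(f,Z)$ with limit $u=(v,w)$. Then $u_n\to u$ in $L^q(K\setminus\Fl(w))$ for all bounded measurable $K\subset(0,\infty)\times D$ and all $1\le q<2$. Along a subsequence,
\begin{equation}\label{eq:limit}
\dv(u_n\otimes u_n)\to\dv(u\otimes u)+(\divh R,0)
\end{equation}
in the sense of distributions, where $R$ is a locally integrable field of non-negative symmetric $2\times2$ matrices which vanishes a.e.\ outside $\Fl(w)$. In particular, if $\Fl(w)$ is a null set, then $u$ is a weak solution of \eqref{eq:NS} with $\varepsilon=0$.
\end{theorem}

Besides the splitting into horizontal diffusion and vertical transport, two devices in the proof have counterparts in \cite{SS}. The nonlinearity is estimated in anisotropic Lebesgue spaces with the help of $\partial_zw=-\divh v$. Also, as in \cite{BS,SS}, the noise does not enter the pressure, so that the pressure is bounded pathwise and one can work with nonlinear functions of $v$. The theorems of \cite{SS} are not used.

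The new ingredient is Proposition \ref{prop:rigidity}. A vertical oscillation of frequency $\xi$ which is transported with speed $w$ has time frequency $-w\xi$. This is the localization principle of Tartar \cite{Tar} and G\'erard \cite{Ger}. A bound on the horizontal gradient forces horizontally neighbouring points to carry the same frequencies, and hence the same value of $w$. The resulting statement resembles H\"ormander's bracket condition \cite{Hor} for $\partial_1$ and $\partial_t+w\partial_z$, but it requires no regularity of $w$. Concentrations are removed by truncation, as in the theory of renormalized solutions \cite{DL,BlM}. This is an instance of concentration-cancellation in the sense of DiPerna and Majda \cite{DM}.

\begin{theorem}[Global existence with noise]\label{thm:noise}
Let $\sigma_k\in H$ satisfy $\sum_k\|\sigma_k\|_{H^2}^2<\infty$, and let their vertical components satisfy
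\begin{equation}\label{eq:nondeg}
\sum_k|\nablah\sigma_{k,3}(x)|^2>0\quad\text{for a.e. }x\in D.
\end{equation}
Then for every $u_0\in H$ and every $f\in L^2_\loc([0,\infty);V')$, there exists a global Leray--Hopf martingale solution of \eqref{eq:NS} with $\varepsilon=0$. Moreover, for almost every path $Z$, every approximating sequence for $(f,Z)$ converges in $L^q_\loc$, $q<2$, to a weak solution.
\end{theorem}

One Brownian motion suffices. For any $\kappa\ne0$, one may take $\sigma_1=(0,0,\kappa\sin x_1)$ on $\T^3$ and $\sigma_1=\kappa(-\partial_z,0,\partial_1)e^{-|x|^2}$ on $\R^3$. By Example \ref{ex:layers}, the last assertion of the theorem is false for $\kappa=0$. To prove the theorem, we show that the contribution of the nonlinearity to $w$ has almost one time derivative in $L^1_\loc$, even if $R\neq0$. It therefore cannot cancel the Brownian part of $w$ on a set of positive measure.

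The same contribution has almost two horizontal derivatives, so roughness in space can replace roughness in time.

\begin{theorem}[Global existence for generic forces]\label{thm:generic}
There is a residual subset $\cG$ of $L^2_\loc([0,\infty);V')$ with the following properties.
\begin{enumerate}
\item For every $f\in\cG$ and every $u_0\in H$, there exists a global Leray--Hopf solution of \eqref{eq:NS} with $\varepsilon=0$ and $Z=0$. Every sequence of Leray--Hopf solutions with these data and with $\varepsilon_n\to0$ has a subsequence which converges to such a solution in $L^q_\loc$, $q<2$.
\item The time-independent forces in $\cG$ form a residual subset of $V'$.
\item There is a time-independent $g\in V'$, belonging to $L^2_zH^{-s}_{x_H}$ for all $s>0$, such that for every $f\in L^2_\loc([0,\infty);V')$ we have $f+\lambda g\in\cG$ for all but countably many $\lambda\in\R$. If $f\in L^2_\loc([0,\infty);H)$, this holds for all $\lambda\ne0$.
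\end{enumerate}
\end{theorem}

We stress that the set $\cG$ constructed below contains no force in $L^2_\loc([0,\infty);H)$. In particular, we do not settle the case $f=Z=0$. In that case, Theorem \ref{thm:compact} only confines a possible defect to the flat set. We make no claim about uniqueness, which fails for deterministic Leray--Hopf solutions even with full viscosity \cite{HWY}.

\subsection{Organization of the paper}
Section \ref{sec:pre} fixes the notation and the notions of solution. In Section \ref{sec:compact}, we bound the pressure, derive a renormalized form of the horizontal momentum equation and prove Theorem \ref{thm:compact}. That section is deterministic. In Section \ref{sec:global}, we study the vertical velocity and prove Theorems \ref{thm:noise} and \ref{thm:generic}. Three known lemmas are stated in the appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Function spaces and notations}
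We set $Q_T=(0,T)\times D$. The norm and the scalar product of $L^2(D)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and the latter symbol also denotes duality pairings. Mixed norms are written as $L^q_zL^r_{x_H}$, with the horizontal norm taken first. The norm of $V$ is given by $\|u\|_V^2=\|u\|^2+\|\nablah u\|^2$, and we identify $V'$ with the divergence-free fields in $L^2_zH^{-1}_{x_H}$. The horizontal and vertical parts of a vector field $f$ are $f_H$ and $f_3$.

Let $u=(v,w)\in V$. Since $\partial_zw=-\divh v$, we have $w\in H^1(D)$. Together with the two-dimensional Ladyzhenskaya inequality, this gives
\begin{equation}\label{eq:aniso}
\|w\|_{H^1}\le C\|u\|_V,\qquad \|u\|_{L^2_zL^4_{x_H}}\le C\|u\|^{1/2}\|u\|_V^{1/2}.
\end{equation}
For a horizontal vector $h$, let $\delta_h\psi(x)=\psi(x+h)-\psi(x)$. For functions on $Q_T$, we abbreviate
\[
\|\psi\|_*=\|\psi\|_{L^2(Q_T)}+\|\nablah\psi\|_{L^2(Q_T)}.
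\]

Let $P_j$, $j\in\mathbb Z$, be the homogeneous Littlewood--Paley blocks in the horizontal variables, with symbols supported in $2^{j-1}\le|\xi_H|\le2^{j+1}$, and let $P_{\le0}=1-\sum_{j\ge1}P_j$. On $\T^3$, we have $P_j=0$ for $j<0$. We define
\[
\cR_{ab}=\partial_a\partial_b(-\Delta)^{-1},\qquad a\in\{1,2\},\quad b\in\{1,2,3\}.
\]
Since $a$ is a horizontal index, $\cR_{ab}=\sum_jP_j\cR_{ab}$ strongly on every $H^s(D)$.

\begin{lemma}\label{lem:riesz}
For all $j\in\mathbb Z$, we have
\[
\|P_j\cR_{ab}N\|_{L^1}\le C\|N\|_{L^1},\qquad
\|P_j\cR_{ab}N\|_{L^{4/3}}\le C2^{j/4}\|N\|_{L^1_zL^{4/3}_{x_H}}.
\]
\end{lemma}

\begin{proof}
On $\R^3$, the horizontal Fourier transform of the kernel of $(-\Delta)^{-1}$ is $e^{-|\xi_H||z|}/(2|\xi_H|)$. The operator $P_0\cR_{ab}$ contains at most one vertical derivative, and its symbol is supported in $1/2\le|\xi_H|\le2$. Integrating by parts in $\xi_H$, we see that its kernel $k$ satisfies $|k(x)|\le C(1+|x_H|)^{-3}e^{-|z|/4}$. The kernel of $P_j\cR_{ab}$ is $8^jk(2^jx)$. Its norm in $L^1$ is bounded, and its norm in $L^{4/3}_zL^1_{x_H}$ is at most $C2^{j/4}$. For $j\ge0$, the periodized kernel obeys the same bounds. Both claims follow from Young's inequality.
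\end{proof}

\subsection{Assumptions on noise}
Let $\cZ$ be the Polish space of continuous paths $Z\colon[0,\infty)\to H\cap H^2(D)$ with $Z(0)=0$, endowed with locally uniform convergence. In all stochastic statements, $\sigma_k\in H$ and $\sum_k\|\sigma_k\|_{H^2}^2<\infty$. Then $\sum_k\sigma_kW_k$ is a Wiener process with paths in $\cZ$, and we denote its law by $\mu$. Since $H^2(D)$ embeds into the continuous functions, $Z(t,x)$ is defined at every point. Condition \eqref{eq:nondeg} is used only in Proposition \ref{prop:paths}.

\subsection{Notion of solution}
Throughout, $f\in L^2_\loc([0,\infty);V')$ and $\varepsilon\in[0,1]$. Terms with a factor $\varepsilon$ or $\sqrt\varepsilon$ are omitted when $\varepsilon=0$. We set
\[
\cE^\varepsilon_T(u)=\sup_{t\in[0,T]}\|u(t)\|^2+\int_0^T\|\nablah u\|^2+\varepsilon\|\partial_zu\|^2\dd t.
\]

\begin{definition}\label{def:solution}
Let $u_0\in H$.
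\begin{enumerate}
\item Let $Z\in\cZ$. A weakly continuous function $u\colon[0,\infty)\to H$ is a \emph{weak solution} for $(\varepsilon,f,Z)$ if $\cE^\varepsilon_T(u)<\infty$ for all $T$ and
\begin{equation}\label{eq:weak}
\langle u(t)-u(0)-Z(t),\phi\rangle=\int_0^t\langle u\otimes u,\nabla\phi\rangle+\langle u,\Deltah\phi+\varepsilon\partial_z^2\phi\rangle+\langle f,\phi\rangle\dd s
\end{equation}
for all $t\ge0$ and all divergence-free $\phi\in C_c^\infty(D)$.
\item A \emph{global Leray--Hopf solution} is a weak solution for $(\varepsilon,f,0)$ such that $u(0)=u_0$ and, for all $t\ge0$,
\begin{equation}\label{eq:energy}
\|u(t)\|^2+2\int_0^t\|\nablah u\|^2+\varepsilon\|\partial_zu\|^2\dd s\le\|u_0\|^2+2\int_0^t\langle f,u\rangle\dd s.
\end{equation}
\item A \emph{global Leray--Hopf martingale solution} consists of a stochastic basis $(\Omega,\cF,(\cF_t),\PP)$, an $(\cF_t)$-Wiener process $Z$ with law $\mu$, and an adapted process $u$ which is almost surely a weak solution for $(\varepsilon,f,Z)$ with $u(0)=u_0$. We require that $\E\,\cE_T^\varepsilon(u)<\infty$ for all $T$ and that, for all $t\ge0$,
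\begin{multline}\label{eq:meanenergy}
\E\|u(t)\|^2+2\E\int_0^t\|\nablah u\|^2+\varepsilon\|\partial_zu\|^2\dd s\\
\le\|u_0\|^2+2\E\int_0^t\langle f,u\rangle\dd s+t\sum_k\|\sigma_k\|^2.
\end{multline}
\end{enumerate}
\end{definition}

For a weak solution, $\dv(u\otimes u)\in L^\infty(0,T;H^{-3})$. Hence \eqref{eq:NS} holds in the sense of distributions with
\[
\nabla p=\nabla(-\Delta)^{-1}\dv\dv(u\otimes u)\in L^\infty(0,T;H^{-3}).
\]
Neither $f$ nor $Z$ appears in this formula, because both are divergence-free.

The following result is classical \cite{Leray,Hopf,BT,FG,BrM}.

\begin{proposition}\label{prop:classical}
Let $0<\varepsilon\le1$ and $u_0\in H$. There exist a global Leray--Hopf solution and a global Leray--Hopf martingale solution. The latter can be chosen such that $\E\,\cE^\varepsilon_T(u)\le C_T$ for all $T$, with $C_T$ independent of $\varepsilon$.
\end{proposition}

The cited works consider the full Laplacian, but the Galerkin construction is the same for the elliptic operator $\Deltah+\varepsilon\partial_z^2$. Inequality \eqref{eq:meanenergy} and the bound on $\E\,\cE_T^\varepsilon$ are inherited from the Galerkin approximations, for which they follow from the It\^o formula, the Burkholder--Davis--Gundy inequality and Gronwall's lemma. The constant does not depend on $\varepsilon$ because $|\langle f,u\rangle|\le\|f\|_{V'}\|u\|_V$.

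\begin{definition}\label{def:approx}
A sequence $(u_n)$ of weak solutions for $(\varepsilon_n,f,Z_n)$ is an \emph{approximating sequence for $(f,Z)$ with limit $u$} if
\begin{enumerate}
\item $\varepsilon_n\to0$, $Z_n\to Z$ in $\cZ$, and $\sup_n\cE_T^{\varepsilon_n}(u_n)<\infty$ for all $T$;
\item $\langle u_n,\phi\rangle\to\langle u,\phi\rangle$ locally uniformly on $[0,\infty)$ for all $\phi\in H$.
\end{enumerate}
\end{definition}

By \eqref{eq:weak}, for every divergence-free test function $\phi$ and $0\le s\le t\le T$, we have
\begin{equation}\label{eq:equi}
|\langle(u-Z)(t)-(u-Z)(s),\phi\rangle|\le C_{\phi,T,f}\,(1+\cE_T^\varepsilon(u))\,|t-s|^{1/2}.
\end{equation}
By the Arzel\`a--Ascoli theorem, (1) thus implies (2) along a subsequence. An approximating sequence $u_n=(v_n,w_n)$ converges weakly in $L^2(0,T;V)$, and
\begin{equation}\label{eq:wstrong}
w_n\to w\quad\text{in }L^2_\loc([0,\infty)\times D).
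\end{equation}
Indeed, by \eqref{eq:aniso}, a spatial mollification at scale $\eta$ changes $w_n$ and $w$ by $O(\eta)$ in $L^2(Q_T)$, and for fixed $\eta$ the mollified functions converge pointwise and boundedly.

\section{Compactness}\label{sec:compact}

\subsection{Pressure bounds}
The pressure can be expressed through horizontal derivatives of $u$ alone. We do not know whether its gradient is integrable, but the following bounds suffice.

\begin{lemma}[Pressure bounds]\label{lem:pressure}
Let $u$ be a weak solution and let $X=L^1(D)+L^2(D)$. With a constant depending only on $T$ and an upper bound for $\cE_T^\varepsilon(u)$, we have
\begin{equation}\label{eq:pH}
\Big|\int_0^T\langle\nablah p,\psi\rangle\dd t\Big|\le C\|\psi\|_{L^\infty}^{1/2}\|\psi\|_*^{1/2}
\end{equation}
for all $\psi\in L^\infty(0,T;H^3)$, and
\begin{equation}\label{eq:pz}
\|P_{\le0}\partial_zp\|_{L^1(0,T;X)}+\sup_{j\ge1}\|P_j\partial_zp\|_{L^1(0,T;X)}\le C.
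\end{equation}
\end{lemma}

\begin{proof}
Since $2\divh(vw)+\partial_z(w^2)=2v\cdot\nablah w$, we have
\[
\dv\dv(u\otimes u)=\dv N,\qquad N=\big(\divh(v\otimes v),\ 2v\cdot\nablah w\big).
\]
As $|N|\le C|u||\nablah u|$, H\"older's inequality and \eqref{eq:aniso} give
\[
\|N\|_{L^1}\le C\|u\|\|u\|_V,\qquad \|N\|_{L^1_zL^{4/3}_{x_H}}\le C\|u\|^{1/2}\|u\|_V^{3/2}.
\]
By Lemma \ref{lem:riesz}, it follows that
\begin{equation}\label{eq:N}
\|N\|_{L^1(Q_T)}+\|P_j\cR_{ab}N\|_{L^1(Q_T)}+2^{-j/4}\|P_j\cR_{ab}N\|_{L^{4/3}(Q_T)}\le C.
\end{equation}
For $a=1,2$, we have $\partial_ap=\sum_b\cR_{ab}N_b$. Let $\tilde P_j=P_{j-1}+P_j+P_{j+1}$. Then
\begin{align*}
\Big|\int_0^T\langle\nablah p,\psi\rangle\dd t\Big|&\le C\sum_j2^{j/4}\|\tilde P_j\psi\|_{L^4(Q_T)}
\le C\|\psi\|_{L^\infty}^{1/2}\sum_j2^{j/4}\|\tilde P_j\psi\|_{L^2(Q_T)}^{1/2}\\
&\le C\|\psi\|_{L^\infty}^{1/2}\|\psi\|_*^{1/2}\sum_j2^{j/4}\min\{1,2^{-j/2}\},
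\end{align*}
and the last series converges. This proves \eqref{eq:pH}. Next, $\partial_z^2=\Delta-\Deltah$ gives
\[
\partial_zp=-N_3+\sum_{a=1}^2(\cR_{a3}N_a-\cR_{aa}N_3),
\]
where on $\T^3$ the spatial mean of $N_3$ has to be added. For $j\ge1$, the bound \eqref{eq:pz} follows from the $L^1$ bounds in \eqref{eq:N}. For $P_{\le0}$, we also sum the $L^{4/3}$ bounds over $j\le0$ and use $L^{4/3}\subset X$.
\end{proof}

\subsection{Renormalization}

\begin{lemma}\label{lem:renorm}
Let $u=(v,w)$ be a weak solution for $(\varepsilon,f,Z)$ and let $y=v-Z_H$. Let $\beta\in C^\infty(\R^2)$ have bounded first and second derivatives, let $\varphi\in C_c^\infty(Q_T)$, and set $\psi=\varphi\nabla\beta(y)$. Then
\begin{multline}\label{eq:renorm}
\Big|\int_{Q_T}\beta(y)(\partial_t\varphi+u\cdot\nabla\varphi)-\varepsilon\,\partial_zv\cdot\partial_z\psi\dd x\dd t\Big|\\
\le C\Big(\|\psi\|_*+\|\varphi\|_{L^\infty}^{1/2}\|\nabla\beta\|_{L^\infty}^{1/2}\|\psi\|_*^{1/2}\Big).
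\end{multline}
The constant depends only on $T$, $f$ and upper bounds for $\cE^\varepsilon_T(u)$ and $\sup_{[0,T]}\|Z\|_{H^2}$.
\end{lemma}

\begin{proof}
Let $w\partial_zy$ denote the distribution $\partial_z(wy)-y\partial_zw$. The horizontal part of \eqref{eq:NS} reads
\[
\partial_ty+v\cdot\nablah y+w\partial_zy-\varepsilon\partial_z^2v=\Phi:=\Deltah v+f_H-u\cdot\nabla Z_H-\nablah p.
\]
The field $u\cdot\nabla Z_H$ is bounded in $L^{4/3}(Q_T)$, since $H^2\subset W^{1,4}$. Together with $\|\Psi\|_{L^4}^2\le\|\Psi\|_{L^\infty}\|\Psi\|_{L^2}$ and \eqref{eq:pH}, this yields
\begin{equation}\label{eq:Phi}
\Big|\int_0^T\langle\Phi,\Psi\rangle\dd t\Big|\le C\big(\|\Psi\|_*+\|\Psi\|_{L^\infty}^{1/2}\|\Psi\|_*^{1/2}\big),\qquad\Psi\in L^\infty(0,T;H^3).
\end{equation}
Let $J_\eta$ be an even, non-negative mollifier in $x$ and let $y_\eta=J_\eta y$. Then
\[
\partial_ty_\eta+u\cdot\nabla y_\eta-\varepsilon\partial_z^2J_\eta v=J_\eta\Phi+r_\eta,
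\]
where $r_\eta\to0$ in $L^1_\loc$. For the term $v\cdot\nablah y$, this holds because $\nablah y\in L^2(Q_T)$. For $w\partial_zy$, it follows from Lemma \ref{lem:DL} and \eqref{eq:aniso}.

The function $y_\eta$ is smooth in $x$ and absolutely continuous in $t$. We multiply its equation by $\psi_\eta=\varphi\nabla\beta(y_\eta)$ and use $\dv u=0$ to get
\begin{multline*}
-\int_{Q_T}\beta(y_\eta)(\partial_t\varphi+u\cdot\nabla\varphi)+\varepsilon\int_{Q_T}\partial_zJ_\eta v\cdot\partial_z\psi_\eta\\
=\int_0^T\langle\Phi,J_\eta\psi_\eta\rangle\dd t+\int_{Q_T}r_\eta\cdot\psi_\eta.
\end{multline*}
We have $\|\psi_\eta\|_{L^\infty}\le\|\varphi\|_{L^\infty}\|\nabla\beta\|_{L^\infty}$. Since $\nabla^2\beta(y_\eta)\to\nabla^2\beta(y)$ boundedly and locally in measure, $\|\psi_\eta-\psi\|_*\to0$. If $\varepsilon>0$, then also $\partial_z\psi_\eta\to\partial_z\psi$ in $L^2$. We apply \eqref{eq:Phi} to $\Psi=J_\eta\psi_\eta$ and let $\eta\to0$.
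\end{proof}

\subsection{Vertical oscillations}
The next result is independent of the Navier--Stokes equations. We regard $\R^4$ as the product of the $(t,z)$-plane and the $x_H$-plane.

\begin{proposition}[Rigidity of oscillations]\label{prop:rigidity}
Let $w\in L^2(\R^4)$ be real. Let $(\theta_n)$ be a bounded sequence of real functions in $L^\infty(\R^4)$, supported in a fixed compact set, such that $\|\nablah\theta_n\|_{L^2}\le M$ and, weakly-$*$, $\theta_n\rightharpoonup0$ and $\theta_n^2\rightharpoonup\fd$. Assume that for every $\rho=\rho(x_H)\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:transport}
\partial_t\int\theta_n\rho\dd x_H+\partial_z\int w\theta_n\rho\dd x_H\to0\quad\text{in }W^{-1,4/3}(\R^2).
\end{equation}
Then for every horizontal vector $h$,
\begin{equation}\label{eq:rigidity}
\int_{\{\delta_hw\ne0\}}\fd\dd x\dd t\le2M^2|h|^2.
\end{equation}
\end{proposition}

\begin{proof}
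Let $(\tau,\xi)$ be the variables dual to $(t,z)$ and let $r=(\tau^2+\xi^2)^{1/2}$. Let $\cM$ be the algebra of Fourier multipliers in $(t,z)$ whose symbols are smooth outside the origin and homogeneous of degree zero. They are bounded on $L^q(\R^4)$ for $1<q<\infty$. They commute with horizontal translations and with multiplication by functions of $x_H$. Let $R_t,R_z\in\cM$ have the symbols $\tau/r$ and $\xi/r$.

\smallskip
\textbf{Step 1}: For every $A\in\cM$, we have
\begin{equation}\label{eq:Xi}
\Xi_n:=AR_t\theta_n+w\,AR_z\theta_n\to0\quad\text{in }L^1_\loc(\R^4).
\end{equation}
On a compact set $K$, the sequence $\Xi_n$ is bounded in $L^1$ and satisfies
\[
\|\delta_h\Xi_n\|_{L^1(K)}\le C(|h|+\|\delta_hw\|_{L^2}).
\]
Hence $\Xi_n$ is approximated in $L^1_\loc$ by its horizontal mollifications, uniformly in $n$. By dominated convergence, it is therefore enough to show that $\int\Xi_n\rho\dd x_H\to0$ in $L^1_\loc(\R^2)$ for every $\rho\in C_c^\infty(\R^2)$.

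Let $a_n=\int\theta_n\rho\dd x_H$ and $b_n=\int w\theta_n\rho\dd x_H$. Then
\[
\int\Xi_n\rho\dd x_H=A(R_ta_n+R_zb_n)+C_n(w\rho),
\]
where
\[
C_n(m)=\int m\,AR_z\theta_n-AR_z(m\theta_n)\dd x_H.
\]
We split the first term by a smooth cut-off at $r\approx1$. The high-frequency part tends to zero in $L^{4/3}$ by \eqref{eq:transport} and Mikhlin's theorem. The sequences $a_n$ and $b_n$ tend to zero weakly in $L^2$ and have a common compact support. Their Fourier transforms thus tend to zero pointwise and boundedly, and the low-frequency part tends to zero in $L^2$.

For the second term, note that $\theta_n$ is bounded in $L^4$ and that the integrand vanishes for $x_H$ outside a fixed bounded set. Hence $\|C_n(m)\|_{L^{4/3}(\R^2)}\le C\|m\|_{L^2(\R^4)}$. By linearity and density, we may assume that $m=m_1(t,z)m_2(x_H)$ with $m_1,m_2\in C_c^\infty$. Then $C_n(m)$ is the commutator $[m_1,AR_z]$ applied to $\int m_2\theta_n\dd x_H$. It tends to zero in $L^2$ by Lemma \ref{lem:Tartar}. This proves \eqref{eq:Xi}.

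\smallskip
\textbf{Step 2}: Let $U\in\cM$ have the symbol $(\tau+i\xi)/(\tau-i\xi)$, and let $c=-(1+iw)/(1-iw)$. Then for every $k\in\N$,
\begin{equation}\label{eq:Uk}
U^k\theta_n-c^k\theta_n\to0\quad\text{in }L^2_\loc(\R^4).
\end{equation}
We start from the identity
\[
2(\tau+w\xi)=(1-iw)(\tau+i\xi)+(1+iw)(\tau-i\xi).
\]
For $k\ge0$, we apply \eqref{eq:Xi} with $A=2U^k(R_t-iR_z)^{-1}\in\cM$ and obtain
\[
(1-iw)U^{k+1}\theta_n+(1+iw)U^k\theta_n\to0\quad\text{in }L^1_\loc.
\]
Since $|1-iw|\ge1$, it follows that $U^{k+1}\theta_n-cU^k\theta_n\to0$ in $L^1_\loc$. As $|c|=1$, induction gives $U^k\theta_n-c^k\theta_n\to0$ in $L^1_\loc$. This sequence is bounded in $L^4$, which yields \eqref{eq:Uk}.

\smallskip
\textbf{Step 3}: Conclusion. The operator $U$ is unitary on $L^2$ and commutes with $\delta_h$. Therefore $\|\delta_hU^k\theta_n\|_{L^2}\le M|h|$, and this bound does not depend on $k$. We write
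\[
\theta_n\,\delta_h(c^k)=\delta_h(c^k\theta_n)-c^k(\cdot+h)\,\delta_h\theta_n .
\]
All terms are supported in a fixed compact set. Letting $n\to\infty$ and using \eqref{eq:Uk}, we get
\[
\int|\delta_h(c^k)|^2\,\fd\dd x\dd t\le4M^2|h|^2\qquad\text{for all }k\in\N.
\]
We have $|\delta_h(c^k)|^2=2-2\operatorname{Re}\omega^k$, where $\omega=c(\cdot+h)\bar c$ has modulus one. Since $c$ is an injective function of $w$, we have $\omega=1$ exactly where $\delta_hw=0$. The Ces\`aro means of $|\delta_h(c^k)|^2$ in $k$ therefore converge pointwise and boundedly to $2\cdot\one_{\{\delta_hw\ne0\}}$. This proves \eqref{eq:rigidity}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compact}}
Let $y_n=v_n-Z_{n,H}$ and $y=v-Z_H$. After passing to a subsequence, $(y_n)$ generates a Young measure $\nu=(\nu_{t,x})$ with barycentre $y$, see Lemma \ref{lem:Young}. We define
\[
R=\int_{\R^2}(\lambda-y)\otimes(\lambda-y)\dd\nu(\lambda).
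\]
Fix $T>0$. Lemma \ref{lem:renorm} applies to $u_n$ with a constant independent of $n$.

\smallskip
\textbf{Step 1}: $\nu$ is a Dirac mass a.e.\ outside $\Fl(w)$.

Let $\beta\in C_c^\infty(\R^2)$ and $\kappa\in C_c^\infty(Q_T)$. On $\T^3$, we take $\kappa$ supported in a coordinate chart, so that in both cases we may work on $\R^4$. Let $\Theta_n=\kappa\beta(y_n)$. Its weak-$*$ limit is $\Theta=\kappa\int\beta\dd\nu$. For $\rho\in C_c^\infty(\R^2)$, we set
\begin{align*}
\ell_n&=\partial_t\int\Theta_n\rho\dd x_H+\partial_z\int w\Theta_n\rho\dd x_H,\\
s_n&=\int\big[(w-w_n)\Theta_n+\varepsilon_n\kappa\nabla\beta(y_n)\cdot\partial_zv_n\big]\rho\dd x_H.
\end{align*}
By \eqref{eq:wstrong} and the energy bound, $s_n\to0$ in $L^2(\R^2)$.

We use \eqref{eq:renorm} with $\varphi=\zeta(t,z)\rho(x_H)\kappa$, where $\zeta\in C_c^\infty(\R^2)$. Since $\nablah\zeta=0$, the right-hand side is at most $C\|\zeta\|_{L^\infty}$. The terms on the left-hand side in which no derivative falls on $\zeta$ obey the same bound, because $\varepsilon_n|\partial_zv_n||\partial_zy_n|$ is bounded in $L^1(Q_T)$. The remaining terms add up to $-\langle\ell_n-\partial_zs_n,\zeta\rangle$. Hence
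\[
|\langle\ell_n-\partial_zs_n,\zeta\rangle|\le C\|\zeta\|_{L^\infty}.
\]
All these distributions are supported in a fixed compact set, and $W^{1,4}(\R^2)$ embeds compactly into the continuous functions on a ball. Thus $(\ell_n)$ is relatively compact in $W^{-1,4/3}(\R^2)$, and it converges in this space to its distributional limit.

It follows that $\theta_n=\Theta_n-\Theta$ satisfies \eqref{eq:transport}. Here $w$ is replaced by zero at distance more than one from the support of $\kappa$. The other assumptions of Proposition \ref{prop:rigidity} follow from the energy bound, and $\fd=\kappa^2\operatorname{Var}_\nu(\beta)$. Summing \eqref{eq:rigidity} over $h=2^{-j}e_a$, we obtain
\[
\int\fd\sum_{a=1}^2\sum_{j\ge1}\one_{\{\delta_{2^{-j}e_a}w\ne0\}}\dd x\dd t<\infty.
\]
Outside $\Fl(w)$ the sum is infinite, so $\fd=0$ a.e.\ there. The claim follows by letting $\beta$ run through a countable family which separates the points of $\R^2$, and $\kappa$ through a countable family without common zeros in $Q_T$.

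Consequently, $R=0$ a.e.\ outside $\Fl(w)$, and $v_n\to v$ in measure on $K\setminus\Fl(w)$. With the $L^2$ bound and \eqref{eq:wstrong}, we get $u_n\to u$ in $L^q(K\setminus\Fl(w))$ for $q<2$. The argument applies to every subsequence, so the whole sequence converges.

\smallskip
\textbf{Step 2}: Concentrations do not contribute to the limit.

Fix $a\in\{1,2\}$ and $\varphi\in C_c^\infty(Q_T)$. Let $\chi\in C_c^\infty(\R^2;[0,1])$ be equal to one on the unit ball. For $L\ge1$, let
\[
\beta_L(\lambda)=\lambda_a\big(1-\chi(\lambda/L)\big).
\]
This function vanishes for $|\lambda|\le L$ and satisfies $|\beta_L|\le|\lambda|$, $|\nabla\beta_L|\le C$ and $|\nabla^2\beta_L|\le C/L$. The set $\{|y_n|>L\}\cap Q_T$ has measure at most $C/L^2$. For $\psi=\varphi\nabla\beta_L(y_n)$, we deduce
\[
\|\beta_L(y_n)\|_{L^1(Q_T)}+\|\psi\|_*+\sqrt{\varepsilon_n}\,\|\partial_z\psi\|_{L^2(Q_T)}\le C/L.
\]
Therefore \eqref{eq:renorm} gives
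\begin{equation}\label{eq:tail}
\sup_n\Big|\int_{Q_T}\beta_L(y_n)\,u_n\cdot\nabla\varphi\dd x\dd t\Big|\le CL^{-1/2}.
\end{equation}

\smallskip
\textbf{Step 3}: Passage to the limit.

The function $\lambda_a-\beta_L(\lambda)$ has compact support. We have $u_n=(y_n+Z_{n,H},w_n)$, where $Z_n$ and $w_n$ converge strongly. Hence, in the sense of distributions,
\[
\big(y_{n,a}-\beta_L(y_n)\big)u_n\to\int\lambda_a\chi(\lambda/L)\,(\lambda+Z_H,w)\dd\nu(\lambda).
\]
As $L\to\infty$, the right-hand side converges in $L^1(Q_T)$ to $y_au+(R_{a1},R_{a2},0)$. Together with \eqref{eq:tail}, this shows
\[
\dv(y_{n,a}u_n)\to\dv(y_au)+(\divh R)_a.
\]
The products $Z_{n,a}u_n$ and $w_nu_n$ converge to $Z_au$ and $wu$, since one factor converges strongly. This proves \eqref{eq:limit}.

If $\Fl(w)$ is a null set, then $R=0$. In this case, the time derivative of \eqref{eq:weak} passes to the limit in the sense of distributions on $(0,\infty)$. Since $u$ is weakly continuous and $\cE^0_T(u)<\infty$ by lower semicontinuity, $u$ is a weak solution for $(0,f,Z)$. \qed

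\section{Global existence}\label{sec:global}

It remains to show that the flat set is negligible. To this end, we separate the part of $w$ which is produced directly by the forces from a more regular remainder.

\subsection{Estimates for the vertical velocity}
Let
\[
w_f(t)=\int_0^te^{(t-s)\Deltah}f_3(s)\dd s.
\]
The map $f\mapsto w_f$ is linear and bounded from $L^2(0,T;V')$ to $L^2(Q_T)$. Let $\cY$ be the set of all $Y\in L^1_\loc([0,\infty)\times D)$ such that for every bounded open $K\subset(0,\infty)\times D$,
\begin{equation}\label{eq:Y}
\|\delta_{re_1}^2Y\|_{L^1(K)}+\|Y(\cdot+r^2,\cdot)-Y\|_{L^1(K)}\le C_K\,r^2\log(1/r),\qquad0<r\le\tfrac12.
\end{equation}
The next lemma does not assume that the limit is a solution.

\begin{lemma}[Bound for the remainder]\label{lem:remainder}
Let $u=(v,w)$ be the limit of an approximating sequence for $(f,Z)$. Then $Y=w-w_f-Z_3$ belongs to $\cY$.
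\end{lemma}

\begin{proof}
The vertical part of \eqref{eq:NS} is
\[
(\partial_t-\Deltah)(w_n-Z_{n,3})=f_3+G_n+\varepsilon_n\partial_z^2w_n,
\]
where $G_n=\Deltah Z_{n,3}-u_n\cdot\nabla w_n-\partial_zp_n$. We define
\[
Y_n(t)=e^{t\Deltah}w_n(0)+\int_0^te^{(t-s)\Deltah}G_n(s)\dd s.
\]
By Duhamel's formula in $H^{-3}$,
\[
w_n-w_f-Z_{n,3}-Y_n=\varepsilon_n\partial_z^2\int_0^te^{(t-s)\Deltah}w_n(s)\dd s,
\]
so that $Y_n\to Y$ in the sense of distributions.

Let $Y_{n,0}=P_{\le0}Y_n$ and $Y_{n,j}=P_jY_n$ for $j\ge1$, and define $G_{n,j}$ in the same way. Recall that $X=L^1(D)+L^2(D)$. By \eqref{eq:aniso}, $u_n\cdot\nabla w_n$ is bounded in $L^1(Q_T)$. With \eqref{eq:pz}, we get $\|G_{n,j}\|_{L^1(0,T;X)}\le C$ for all $n$ and $j\ge0$.

Bernstein's inequality and the bound $\|e^{t\Deltah}P_jG\|_X\le Ce^{-c4^jt}\|P_jG\|_X$ hold in $X$, because they follow from $L^1$ bounds on convolution kernels, see \cite[Lemmas 2.1 and 2.4]{BCD}. Using also $\partial_tY_{n,j}=\Deltah Y_{n,j}+G_{n,j}$, we obtain
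\[
4^j\|Y_{n,j}\|_{L^1(0,T;X)}+\|\nablah^2Y_{n,j}\|_{L^1(0,T;X)}+\|\partial_tY_{n,j}\|_{L^1(0,T;X)}\le C.
\]
Hence the norms of $\delta^2_{re_1}Y_n$ and $Y_n(\cdot+r^2,\cdot)-Y_n$ in $L^1(0,T-1;X)$ are bounded by
\[
C\sum_{j\ge0}\min\{r^2,4^{-j}\}\le Cr^2\log(1/r).
\]
Since $T$ is arbitrary and $X\subset L^1_\loc(D)$, the functions $Y_n$ satisfy \eqref{eq:Y} uniformly in $n$. The norm of $L^1(K)$ is lower semicontinuous under convergence of distributions, and the claim follows.
\end{proof}

We call a pair $(f,Z)$ \emph{non-degenerate} if $\Fl(w_f+Z_3+Y)$ is a null set for every $Y\in\cY$. This property refers neither to the initial data nor to a particular solution. Theorem \ref{thm:compact} and Lemma \ref{lem:remainder} give the following.

\begin{corollary}\label{cor:closed}
If $(f,Z)$ is non-degenerate, then every approximating sequence for $(f,Z)$ converges in $L^q_\loc$, $q<2$, and its limit is a weak solution for $(0,f,Z)$.
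\end{corollary}

\subsection{Non-degeneracy of the noise}

\begin{proposition}\label{prop:paths}
Assume \eqref{eq:nondeg} and fix $f$. Then $(f,Z)$ is non-degenerate for all $Z$ outside a $\mu$-null set.
\end{proposition}

\begin{proof}
For $h\in\{2^{-j}e_a\mid j\in\N,\ a=1,2\}$ and $m\in\N$, let
\[
S_h(x)^2=\sum_k|\delta_h\sigma_{k,3}(x)|^2,\qquad K_{h,m}=(0,m)\times\{x\mid|x|<m,\ S_h(x)>1/m\}.
\]
For a.e.\ $x$, there are $k$ and $a$ such that the classical derivative $\partial_a\sigma_{k,3}(x)$ exists and is not zero. At such a point, $S_{2^{-j}e_a}(x)>0$ for all large $j$. For any function $w$, the set $\Fl(w)$ is therefore covered, up to a null set, by the countably many sets $K_{h,m}\cap\{\delta_hw=0\}$. So it suffices to treat one pair $(h,m)$. We write $K=K_{h,m}$.

For $\tau>0$, let
\[
\Gamma_\tau(t,x)=\tau^{-3/4}\big[\delta_h(w_f+Z_3)(t+\tau,x)-\delta_h(w_f+Z_3)(t,x)\big].
\]
Under $\mu$, this is a Gaussian random variable with variance $\tau^{-1/2}S_h(x)^2$. Whatever its mean is, we have $\mu(|\Gamma_\tau(t,x)|\le1)\le m\tau^{1/4}$ for $(t,x)\in K$. Let $\tau_l=4^{-l}$. By Fubini's theorem, $\sum_l|K\cap\{|\Gamma_{\tau_l}|\le1\}|$ has finite expectation. Hence, for $\mu$-a.e.\ $Z$,
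\begin{equation}\label{eq:rough}
|K\cap\{|\Gamma_{\tau_l}|\le1\}|\to0\quad\text{as }l\to\infty.
\end{equation}

Fix such a path. Let $Y\in\cY$ be arbitrary, and set $w=w_f+Z_3+Y$ and
\[
B=K\cap\{\delta_hw=0\},\qquad B_\tau=\{(t,x)\in B\mid(t+\tau,x)\in B\}.
\]
By continuity of translations in $L^1$, we have $|B_\tau|\to|B|$ as $\tau\to0$. On $B_\tau$,
\[
\Gamma_\tau=-\tau^{-3/4}\,\delta_h\big(Y(\cdot+\tau,\cdot)-Y\big).
\]
By \eqref{eq:Y} and Chebyshev's inequality, it follows that
\[
|B_\tau|\le|K\cap\{|\Gamma_\tau|\le1\}|+C\tau^{1/4}\log(1/\tau).
\]
Taking $\tau=\tau_l$ and using \eqref{eq:rough}, we conclude that $|B|=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:noise}}
The assertion on approximating sequences follows from Proposition \ref{prop:paths} and Corollary \ref{cor:closed}.

To prove existence, let $(u_n,Z_n)$ be the martingale solutions from Proposition \ref{prop:classical} with $\varepsilon_n=1/n$. Let $(\phi_l)$ be an orthonormal basis of $H$ consisting of divergence-free test functions. We consider
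\[
\Sigma_n=\Big((\langle u_n,\phi_l\rangle)_{l\in\N},\ Z_n,\ (\cE^{\varepsilon_n}_m(u_n))_{m\in\N}\Big)
\]
as random variables in the Polish space $C([0,\infty))^{\N}\times\cZ\times\R^{\N}$. Their laws are tight. For the last component, this follows from the uniform moment bound. The second component has the fixed law $\mu$. For the first, we use in addition \eqref{eq:equi} and the Arzel\`a--Ascoli theorem. By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and change the probability space so that $\Sigma_n$ converges almost surely.

On the new space, the first component of $\Sigma_n$ still defines a weak solution $u_n$ for $(\varepsilon_n,f,Z_n)$ with $u_n(0)=u_0$, and the last component still gives its energies. Indeed, this is a Borel condition on $\Sigma_n$. The energies are lower semicontinuous functions of the first component, and for fixed $\varepsilon>0$, equation \eqref{eq:weak} on $[0,m]$ is a closed condition on each sublevel set of $\cE_m^\varepsilon$.

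Since the energies converge almost surely, they are almost surely bounded in $n$. Thus $(u_n)$ is almost surely an approximating sequence for $(f,Z)$, where $Z=\lim Z_n$ has the law $\mu$. By the first part of the proof, its limit $u$ is almost surely a weak solution for $(0,f,Z)$, and $u(0)=u_0$.

For every $s$, the process $Z_n(s+\cdot)-Z_n(s)$ is independent of the restriction of $(u_n,Z_n)$ to $[0,s]$. Independence is preserved in the limit. Hence $Z$ is a Wiener process with respect to the augmented filtration generated by $(u,Z)$, and $u$ is adapted to this filtration.

Finally, $\E\,\cE^0_T(u)\le C_T$ by lower semicontinuity and Fatou's lemma. The variables $\int_0^t\langle f,u_n\rangle\dd s$ converge almost surely and are bounded in $L^2(\Omega)$, so their expectations converge. Another application of Fatou's lemma gives \eqref{eq:meanenergy} with $\varepsilon=0$. \qed

\subsection{Proof of Theorem \ref{thm:generic}}
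For $j\in\N$, let $\Lambda_j=4^jj^{-3}\delta^2_{2^{-j}e_1}$. We define
\[
B_f=\{(t,x)\mid\Lambda_jw_f(t,x)\to0\text{ as }j\to\infty\},\qquad\cG=\{f\mid B_f\text{ is a null set}\}.
\]

\smallskip
\textbf{Step 1}: Existence for $f\in\cG$.

Let $Y\in\cY$ and $w=w_f+Y$. By \eqref{eq:Y}, we have $\sum_j\|\Lambda_jY\|_{L^1(K)}\le C\sum_jj^{-2}$, and so $\Lambda_jY\to0$ a.e. Since $\delta_h^2=\delta_{2h}-2\delta_h$, at every point of $\Fl(w)$ we have $\Lambda_jw=0$ for all large $j$. Hence $\Fl(w)\subset B_f$ up to a null set, and $(f,0)$ is non-degenerate.

Now let $u_n$ be Leray--Hopf solutions with initial value $u_0$ and $\varepsilon_n\to0$. Such solutions exist by Proposition \ref{prop:classical}. Their energies are bounded by \eqref{eq:energy} and Gronwall's lemma, so a subsequence is an approximating sequence for $(f,0)$. By Corollary \ref{cor:closed}, it converges in $L^q_\loc$ to a weak solution. Inequality \eqref{eq:energy} passes to the limit by weak lower semicontinuity. This proves (1).

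\smallskip
\textbf{Step 2}: There is a time-independent $g$ such that
\begin{equation}\label{eq:g}
\limsup_{j\to\infty}|\Lambda_jw_g|=\infty\quad\text{a.e.}
\end{equation}
On $\T^3$, let $\chi=1$. On $\R^3$, let $\chi\not\equiv0$ be a real Schwartz function with Fourier support in the unit ball. Then $\chi$ is analytic and thus $\chi\ne0$ a.e. For $l\ge2$, we set
\[
g_l=(-\partial_z,0,\partial_1)\big(2^{-l}\chi(x)\sin(2^lx_1)\big),\qquad g=\sum_{l\in J}l^4g_l,\qquad J=\{2^{2^m}\mid m\ge0\}.
\]
The fields $g_l$ are divergence-free and $\|g_l\|_{L^2_zH^{-s}_{x_H}}\le C_s2^{-ls}$. Hence $g\in L^2_zH^{-s}_{x_H}$ for all $s>0$.

Write $\chi(x)=\int e^{ix\cdot\xi}\dd\hat\chi(\xi)$ and $\eta=2^le_1+\xi_H$. Then
\[
\delta^2_{2^{-j}e_1}w_{g_l}=\operatorname{Re}\Big[e^{i2^lx_1}\int\frac{\eta_1}{2^l}\,\frac{1-e^{-t|\eta|^2}}{|\eta|^2}\,\big(e^{i2^{-j}\eta_1}-1\big)^2e^{ix\cdot\xi}\dd\hat\chi(\xi)\Big].
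\]
It follows that $4^j|\delta^2_{2^{-j}e_1}w_{g_l}|\le C\min\{1,4^{j-l}\}$. For $l=j\to\infty$ and fixed $t>0$, it also follows that
\[
4^j\delta^2_{2^{-j}e_1}w_{g_j}=-4\sin^2(\tfrac12)\,\chi(x)\cos(2^jx_1+1)+o(1).
\]
If $j\in J$, then every other $l\in J$ satisfies $l\le\sqrt j$ or $l\ge j^2$. These indices together contribute $O(j^2)$ to $4^j\delta^2_{2^{-j}e_1}w_g$. Therefore
\[
\Lambda_jw_g=j\big[-4\sin^2(\tfrac12)\,\chi(x)\cos(2^jx_1+1)+o(1)\big],\qquad j\in J,\ j\to\infty.
\]
The cosine cannot tend to zero along $J$ on a set $E$ of positive finite measure, since $\int_E\cos^2(2^jx_1+1)\dd x\to|E|/2$ by the Riemann--Lebesgue lemma. This proves \eqref{eq:g}.

\smallskip
\textbf{Step 3}: Proof of (3).

For $\lambda\ne\lambda'$, linearity gives $B_{f+\lambda g}\cap B_{f+\lambda'g}\subset B_g$, and $B_g$ is a null set by \eqref{eq:g}. Since the Lebesgue measure is $\sigma$-finite, at most countably many of the sets $B_{f+\lambda g}$ have positive measure.

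If $f\in L^2_\loc([0,\infty);H)$, then $\nablah^2w_f\in L^2(Q_T)$. Hence $\|\Lambda_jw_f\|_{L^2(Q_T)}\le Cj^{-3}$ and $\Lambda_jw_f\to0$ a.e. In this case, $f\notin\cG$, whereas
\begin{equation}\label{eq:dense}
\limsup_{j\to\infty}|\Lambda_jw_{f+\lambda g}|=\infty\quad\text{a.e., for all }\lambda\ne0.
\end{equation}

\smallskip
\textbf{Step 4}: $\cG$ is residual.

For $m\in\N$, let
\[
E_m(f)=\Big\{(t,x)\ \Big|\ t<m,\ |x|<m,\ \sup_{j\ge m}|\Lambda_jw_f(t,x)|\le1\Big\}
\]
and $\mathcal O_m=\{f\mid|E_m(f)|<1/m\}$. If $f_n\to f$, then along a subsequence $\Lambda_jw_{f_n}\to\Lambda_jw_f$ a.e.\ for every $j$. Along this subsequence, $\limsup_n\one_{E_m(f_n)}\le\one_{E_m(f)}$ a.e., and Fatou's lemma gives $\limsup_n|E_m(f_n)|\le|E_m(f)|$. Thus the complement of $\mathcal O_m$ is closed. Since $H$ is dense in $V'$, it follows from \eqref{eq:dense} that $\mathcal O_m$ is dense in $L^2_\loc([0,\infty);V')$, and that its time-independent elements are dense in $V'$.

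Let $f\in\bigcap_m\mathcal O_m$. The sets $E_m(f)$ increase with $m$ and their measures tend to zero, so they are all null sets. Their union contains $B_f$, and hence $f\in\cG$. This shows that $\cG$ is residual and proves (2). \qed

\appendix

\section{Auxiliary results}

\begin{lemma}[{\cite[Lemma II.1]{DL}}]\label{lem:DL}
Let $w\in L^2(0,T;H^1(D))$ and $y\in L^\infty(0,T;L^2(D))$, and let $J_\eta$ be a standard mollifier in $x$. Then $J_\eta(w\partial_zy)-w\partial_zJ_\eta y\to0$ in $L^1(0,T;L^1_\loc(D))$ as $\eta\to0$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 1.7]{Tar}}]\label{lem:Tartar}
Let $A$ be a Fourier multiplier on $\R^d$ whose symbol is continuous outside the origin and homogeneous of degree zero, and let $m\in C_0(\R^d)$. Then the commutator $[m,A]$ is compact on $L^2(\R^d)$.
\end{lemma}

\begin{lemma}[Young measures, see \cite{Ball}]\label{lem:Young}
Let $y_n\rightharpoonup y$ in $L^2(Q_T;\R^2)$ for every $T$. There are a subsequence and a measurable family $(\nu_{t,x})$ of probability measures on $\R^2$ such that $\beta(y_n)\rightharpoonup\int\beta\dd\nu$ weakly-$*$ in $L^\infty$ for all $\beta\in C_0(\R^2)$. Moreover, $\int|\lambda|^2\dd\nu\in L^1(Q_T)$ and $\int\lambda\dd\nu=y$. The subsequence converges in measure on every set of finite measure on which $\nu$ is a Dirac mass.
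\end{lemma}

\end{document}
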